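# Logarithmic lower bounds for class numbers and principal 2-blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that every finite group $G$ has at least $c\log|G|$ conjugacy classes. We prove this for all groups with no nontrivial normal subgroup of odd order. For arbitrary groups we prove it up to a factor $\log\log\log|G|$; the best previous loss was $(\log\log|G|)^{3+\varepsilon}$. We also show that a principal 2-block with defect group $P$ has at least $c\log|P|$ irreducible characters.

## 1. Introduction

Groups are finite, logarithms are to base 2, and $k(G)$ is the number of conjugacy classes of $G$. Brauer's Problem 3 [Br] asks for good lower bounds on $k(G)$. The standing conjecture (see [BMT, K]) is that
$$k(G)\ge c\log|G| \tag{1}$$
for an absolute constant $c>0$.

**Previous results.** Pyber [P] proved $k(G)\ge c\log|G|/(\log\log|G|)^8$. Keller [K] lowered the exponent to 7, and Baumeister, Maróti and Tong-Viet [BMT] lowered it to $3+\varepsilon$. For solvable groups Keller obtained the exponent 1, which is the limit of Pyber's method. Inequality (1) is known for supersolvable groups [C] and for groups with trivial solvable radical [BMT]. Jaikin-Zapirain [J] proved a super-logarithmic bound for nilpotent groups.

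**New results.** In each statement $c>0$ is an absolute constant.

**Theorem A.** *Every group $G$ of order at least 16 satisfies*
$$k(G)\ge c\,\frac{\log|G|}{\log\log\log|G|}.$$

**Theorem B.** *Let $e\ge1$. Suppose that, for every odd prime $p$, the abelian normal $p$-subgroups of $G$ have exponent at most $p^e$. Then $k(G)\ge (c/e)\log|G|$. In particular, (1) holds for all groups with no nontrivial normal subgroup of odd order.*

**Theorem C.** *Let $B_0$ be the principal 2-block of $G$ and $P$ a Sylow 2-subgroup. Then $k(B_0)\ge c\log|P|$.*

Theorems A and B are new even for solvable groups. Theorem C is a logarithmic form of Brauer's Problem 21 for principal 2-blocks. Moretó and Schaeffer Fry [MS] solved that problem for principal blocks and asked for asymptotically good bounds. A solution for all blocks, with an explicit bound, is announced in [X].

We do not prove (1) for all groups. The remaining factor in Theorem A arises only from abelian normal subgroups of large odd exponent (Lemma 8).

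**Method.** Rizo, Schaeffer Fry and Vallejo [RSV] study principal blocks with five characters through Brauer's formula
$$k(B_0)=\sum_x l(B_0(C_G(x))), \tag{2}$$
where $x$ runs over the classes of $p$-elements. A small left side forces centralizers to have few Brauer characters, and this restricts the normal structure. Simple factors are then handled by counting automorphism orbits.

We apply this idea along a chief series. Most factors then have vector stabilizers with very few $p$-regular classes, and Section 3 extracts structure from this. Section 4 uses that structure to gain a logarithmic factor by counting orbits at many scales. The idea of gaining classes from element orders comes from [J].

## 2. Preliminaries

We write $a\ll b$ for $a=O(b)$. All implied constants are absolute. For a fixed prime $p$, let $l(G)$ be the number of $p$-regular classes of $G$. The *rank* of a group is the least $\sigma$ such that every subgroup has at most $\sigma$ generators.

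We use the following standard facts. The number $k(G)$ is the average of $|C_G(x)|$ over $G$. Neither $k$ nor $l$ increases on passing to a quotient. For $N\trianglelefteq G$ we have $k(N)\le|G:N|k(G)$ and $l(G)\le|G:N|l(N)$. If $N$ is a $p$-group, the $p$-regular classes of $G$ and $G/N$ correspond bijectively.

For a simple group $S$ of Lie type, $\rho$ denotes the rank of the ambient algebraic group and $q$ the usual field parameter. (For Suzuki and Ree groups the field has $q^2$ elements.) We call $S$ *low* if $\rho<100$. We use the classification of finite simple groups and these results.

* **(E1)** [BMT, Theorem 2.1] If $G$ has trivial solvable radical, then $\log|G|\ll(\log k(G))^4$.
* **(E2)** [K, Theorem B] If $G$ is solvable and $\Phi(G)=1$, then $|G|\le k(G)^{O(1)}$.
* **(E3)** [BP, Theorem 1] Let $a\ge5$. If a permutation group of degree $t$ has no composition factor $A_n$ with $n>a$, and has $m$ orbits on subsets, then $t\ll a\log m$.
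* **(E4)** [HM, Theorem 1.4] A simple group of Lie type has more than $q^\rho/(17\rho^2)$ classes of $p$-regular elements, for every prime $p$.
* **(E5)** [LS] A nontrivial projective representation of such a group in non-defining characteristic has degree $\gg q$.
* **(E6)** [HH, Theorem B] A $p$-solvable linear group in characteristic $p$, of order divisible by $p$ and with $O_p=1$, has degree at least $p-1$.

Let $R$ be the solvable radical of $G$. Applying (E2) to $R/\Phi(R)$, and then (E1) to $G/R$, gives
$$|G:F(G)|\le (k(G)\,|G:R|)^{O(1)},\qquad \log|G:F(G)|\ll(\log k(G))^4. \tag{3}$$

**Lemma 1.** *Let $S$ be nonabelian simple, and let $m$ be the number of $\operatorname{Aut}(S)$-orbits on its $p$-regular elements.*

*(a) We have $\log|\operatorname{Aut}S|\le(\log 2m)^{O(1)}$. If $S$ is low, then $|\operatorname{Aut}S|\le m^{O(1)}$.*

*(b) If $S$ is not a low group of Lie type, then $S$ contains $C_e\times C_e$ for some $e$ with $p\nmid e$ and $\log|S|\le(2+\log e)^{O(1)}$.*

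*Proof.* Since $m\ge2$, we may ignore finitely many groups.

Let $S=A_n$, and let $\pi$ be the set of odd primes other than $p$ that are at most $\sqrt{n/2}$. Their sum is at most $n/2$, and $|\pi|\ge n^{1/3}$ for large $n$. If $e$ is their product, then $C_e\times C_e\le S$. Both $m$ and $e$ are at least $2^{|\pi|}$, which gives (a) and (b).

Let $S$ be of Lie type. Then $|S|\le q^{4\rho^2}$ and $|\operatorname{Out}S|\ll\rho\log q$. By (E4), $m\ge q^{\rho/2}$ with finitely many exceptions. This gives (a).

If $\rho\ge100$, then $S$ is classical and contains a central quotient of $\mathrm{SL}_{\lfloor\rho/2\rfloor}(q)$. So it contains $\mathrm{SL}_{j+1}(q)\times \mathrm{SL}_{j+1}(q)$ with $j=\lfloor\rho/10\rfloor$. The group $\mathrm{SL}_{j+1}(q)$ has elements of the coprime orders $(q^j-1)/(q-1)$ and $(q^{j+1}-1)/(q-1)$. One of these is prime to $p$, which gives (b). ∎

**Lemma 2.** *Let $r$ be a prime and let $Y\le \mathrm{GL}_d(r)$ be irreducible, with $m$ orbits on vectors. Suppose $Y$ has no composition factor $A_n$ with $n>a$, where $a\ge5$. Put $\tau=a+\log m+\log d$. Then $Y$ has a subnormal series of length at most $\tau^{O(1)}$ in which each factor is*

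* *cyclic, or*
* *simple of order at most $2^{\tau^{O(1)}}$, or*
* *nonabelian simple with a nontrivial projective representation of degree at most $d$ in characteristic $r$.*

*Proof.* Suppose first that $Y$ is primitive. Every normal subgroup acts homogeneously, so its absolutely irreducible constituents are faithful. Let $Z$ be a maximal abelian normal subgroup and put $C=C_Y(Z)$. Since $Z$ spans a field, both $Z$ and $Y/C$ are cyclic.

The group $F=F(C)$ is an $r'$-group with centre $Z$. If it had class $c\ge3$, then $\gamma_{c-1}(F)Z$ would be a larger abelian normal subgroup. So $F$ has class at most 2, and its faithful irreducible characters have degree $|F:Z|^{1/2}$. Hence $|F:Z|\le d^2$.

Let $E$ be the product of the components of $C$, with simple quotients $S_1,\dots,S_u$. An absolutely irreducible constituent for $E$ is a tensor product of $u$ nontrivial modules. So $u\le\log d$, and each $S_i$ is a factor of the third kind.

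Let $D$ consist of the elements of $C$ that centralize $F$ and normalize every component. Then
$$|C:D|\le u!\,|\operatorname{Aut}(F/Z)|\,|\operatorname{Hom}(F/Z,Z)|\le2^{O(\tau^2)}.$$
Since $C_C(FE)=Z$, the group $D/ZE$ embeds in $\prod_i\operatorname{Out}(S_i)$. It therefore has a series with $O(u)$ cyclic factors. Refining $1\le Z\le ZE\le D\le C\le Y$ gives the required series.

In general, write the module as $U_1\oplus\dots\oplus U_t$, where $Y$ permutes the summands and each stabilizer acts primitively on its summand. Considering supports of vectors shows that $Y$ has at most $m$ orbits on sets of summands. So $t\ll a\log m$ by (E3).

Let $N$ be the kernel of this permutation action, and let $N_i$ be the kernel of $N$ on $U_1\oplus\dots\oplus U_i$. Each $N_{i-1}/N_i$ is a subnormal subgroup of a primitive group, and so inherits a series of the required kind. Finally, $|Y:N|\le t!$. ∎

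## 3. Modules of low cost

For a finite $\mathbb F_pG$-module $U$, define
$$\operatorname{cost}_G(U)=\sum_u l(G_u),$$
where $u$ runs over representatives of the nonzero orbits.

**Lemma 3.** *Let $U_0,\dots,U_{n-1}$ be the factors of a $G$-composition series of a normal $p$-subgroup of $G$. Then $\sum_i\operatorname{cost}_G(U_i)<k(G)$.*

*Proof.* We use the class version of (2), namely $k(G)=\sum_x l(C_G(x))$, which sorts classes by their $p$-part. Let $U$ be a minimal normal $p$-subgroup. Exactly $\operatorname{cost}_G(U)$ classes have $p$-part in $U\setminus\{1\}$. Every class of $G/U$ is the image of one of the other classes. So $k(G)\ge k(G/U)+\operatorname{cost}_G(U)$. Factoring out $U$ does not change the remaining costs, and induction finishes the proof. ∎

Fix $K\ge4$. Call a number **tiny** if it is at most $(\log K)^{O(1)}$, and **small** if its logarithm is tiny. A group is small if its order is. A product of a tiny number of small numbers is small, and so is the automorphism group of a small group.

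We need the following observation.

**(∗)** *Let $N\le M$ be normal subgroups of $\Gamma$, with $M/N$ a direct product of nonabelian simple groups. Suppose $M$ contains at most $K$ of the $p$-regular classes of $\Gamma$. Then each simple factor is small. If the alternating composition factors of $\Gamma$ have tiny degree, then the number of simple factors is tiny.*

The first claim follows from Lemma 1(a). The second follows from (E3), since every set of factors is the support of a $p$-regular element.

Call a group **$K$-linear** if it has a faithful semisimple $\mathbb F_p$-module whose irreducible constituents have dimension at most $K$. Such a group has $O_p=1$. If $X$ is a subgroup of a $K$-linear group, then $X/O_p(X)$ is $K$-linear, as one sees by passing to composition factors.

**Lemma 4.** *Let $Y$ be $K$-linear with $l(Y)\le K$. Then the elements of $Y$ have small order, and $\Phi(Y)$ is a $p'$-group of small index.*

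*Proof.* By (∗), the nonabelian composition factors of $Y$ are small. In particular, the alternating ones have tiny degree.

Let $s$ be a $p'$-element of prime power order $e$. On some constituent, $s$ has an eigenvalue $\zeta$ of order $e$. If $s^j$ is conjugate to $s$, then $\zeta^j$ is one of the at most $K$ eigenvalues of $s$ on that constituent. So the generators of $\langle s\rangle$ lie in at least $\varphi(e)/K$ classes, and $e\le2K^2$.

The order of an arbitrary $p'$-element has at most $K$ divisors, hence at most $\log K$ distinct prime factors. It is therefore small.

If $p$ divides $|Y|$, then by (E6) either $p\le K+1$ or $p$ divides the order of a nonabelian composition factor. So $p$ is small. A $p$-element has order at most $pK$. Thus all element orders are small.

Since $O_p(Y)=1$, both $F(Y)$ and $\Phi(Y)$ are $p'$-groups. Put $\bar Y=Y/\Phi(Y)$. Its generalized Fitting subgroup is a direct product $N_1\times\dots\times N_u$ of minimal normal subgroups, none of them a $p$-group. Considering supports gives $2^u\le K$. A nonabelian $N_i$ is small by (∗).

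Suppose $N_i$ is abelian, of order $r^d$ with $r$ prime. Then $\bar Y$ has at most $K$ orbits on $N_i$. Cyclic sections and composition factors of $\bar Y$ are small, so Lemma 2 gives
$$d\le\log|N_i|\le\log K+\log|\bar Y:C_{\bar Y}(N_i)|\le(\log K+\log d)^{O(1)}.$$
Hence $d$ is tiny and $N_i$ is small.

So $F^*(\bar Y)$ is small. It contains its own centralizer, so $\bar Y$ is small. ∎

**Proposition 5.** *Suppose $G$ has an irreducible $\mathbb F_p$-module $U$ with $\dim U\le K$ and $\operatorname{cost}_G(U)\le K$.*

*(a) The index $|G:F(G)|$ is at most a small number times $k(G)^{O(1)}$.*

*(b) If $G$ is $K$-linear and $e_1$ is small, then $G$ has a small number of classes of $p'$-elements of order at most $e_1$.*

*Proof.* Put $C=C_G(U)$ and $Y=G/C$.

*Step 1: the structure of $Y$.* Apply Lemma 4 to the groups $Y_u/O_p(Y_u)$ for $u\ne0$. It gives a small bound $e_0$ on the orders of the $p'$-elements of $Y$ that have eigenvalue 1.

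Suppose $C_e\times C_e$ is a section of $Y$, with $p\nmid e$. A minimal subgroup $M$ mapping onto it has the kernel inside $\Phi(M)$. So $M$ is a nilpotent $p'$-group, and is monomial over $\overline{\mathbb F}_p$. Hence some subgroup $M_0$ of index at most $K$ stabilizes a line.

Let $M_1$ be the kernel of $M_0$ on that line. Then $M_0/M_1$ is cyclic, and the elements of $M_1$ have order at most $e_0$. Taking images in $C_e\times C_e$ gives $e^2\le K\,e\,e_0^2$. So $e$ is small.

By Lemma 1(b), each nonabelian composition factor of $Y$ is small or low. Also $Y$ has at most $K+1$ orbits on $U$. Lemma 2 and (E5) now give:

> $Y$ has a subnormal series of tiny length, each factor of which is cyclic, small simple, or low of characteristic $p$.

Let $r\ne p$ be a prime. An $r$-subgroup of a low group of characteristic $p$ normalizes a maximal torus of the algebraic group, so it has bounded rank. Hence the $r$-subgroups of $Y$ have rank at most some tiny $\sigma$. Being monomial of degree at most $K$, they have derived length at most $1+\log K$.

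*Step 2: proof of (a).* The subgroup $C$ lies in every $G_u$, so it contains at most $K$ of the $p$-regular classes of $G$. By (∗), its nonabelian composition factors are small. Thus every nonabelian composition factor of $G$ is small or low, and the alternating ones have tiny degree.

Let $R$ be the solvable radical, and write $\operatorname{Soc}(G/R)=S_1\times\dots\times S_t$. By (∗), a tiny number of the $S_i$ lie in $CR/R$. The product of the others embeds as a normal subgroup of $G/CR$, so their number is tiny by Step 1. Hence $t$ is tiny.

Let $m_i$ be the number $m$ of Lemma 1 for $S_i$. Then $\prod m_i\le t!\,k(G)$. By Lemma 1(a),
$$|G:R|\le t!\prod_i|\operatorname{Aut}S_i|$$
is at most a small number times $k(G)^{O(1)}$. Now apply (3).

*Step 3: classes in $Y$.* Let $r\neq p$ be a prime, let $e\le e_1$ be a power of $r$, and let $M$ be an $r$-subgroup of $Y$. Let $B$ be an abelian normal subgroup of $M$, and let $x\in M$ satisfy $x^e=1$.

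The $B$-classes of solutions of $y^e=1$ in $xB$ correspond to the elements of $H^1(C_e,B)$. This group has exponent dividing $e$ and at most $\sigma$ generators. By induction along the derived series, $M$ has at most $e^{\sigma(1+\log K)}$ classes of solutions. By Sylow's theorem the same small bound holds in every subgroup of $Y$.

A $p'$-element of order at most $e_1$ is a commuting product of at most $\log e_1$ elements of prime power order. Choose these one at a time, each up to conjugacy in the centralizer of the previous ones. This shows that $Y$ has a small number of classes of such elements.

*Step 4: proof of (b).* Fix $u\ne0$ and put $X=G_u$. By Lemma 4, $X/CO_p(X)$ has a nilpotent normal $p'$-subgroup of small index and small exponent. This subgroup is a section of $Y$, so it has tiny rank and tiny derived length. Hence $X/CO_p(X)$ is small.

Now $O_p(X)\cap C\le O_p(C)\le O_p(G)=1$, so $O_p(X)$ centralizes $C$. Therefore $l(C)\le|X:CO_p(X)|\,l(X)$ is small.

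By Step 3, every $p'$-element of order at most $e_1$ is conjugate into one of a small number of subgroups $\langle s\rangle C$ with $|\langle s\rangle C:C|\le e_1$. Each of these has at most $e_1\,l(C)$ classes of $p$-regular elements. ∎

## 4. Abelian normal subgroups

In Sections 4 and 5 put
$$k=k(G),\qquad L=\log k,\qquad K=L^6.$$
By Landau's theorem only finitely many groups have a given class number, so we may assume that $k$ is large. Tiny numbers are then $o(L)$, and small numbers are $k^{o(1)}$.

If $N\le M$ are normal in $G$ and $F(G)$ centralizes $M/N$, then counting $G$-orbits gives
$$|M/N|\le k\,|G:F(G)|. \tag{4}$$
By (3), the abelian chief factors of $G$ therefore have dimension at most $K$.

For an abelian normal $p$-subgroup $A$, let $\operatorname{len}(A)$ be its composition length as a $G$-module. Lemma 3 gives $\operatorname{len}(A)<k$. We shall improve this by a factor of order $L$.

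**Lemma 6.** *Let $A$ be an abelian normal $p$-subgroup, and suppose that $A$ is elementary or $p=2$. Let $x\in G$ have $p'$-part $s$. Write $|C_A(s)|=p^D$ and $|C_A(x)|=p^f$. Then*
$$|C_G(x)|\ge \frac{D\,p^f}{f+K}.$$

*Proof.* Let $o$ be the $p$-part of the order of $xA$. Then $|C_G(x)|\ge o\,p^f$.

If $A$ is elementary, the $p$-part of $x$ acts on $C_A(s)$ with $f$ Jordan blocks, each of size at most $o$. So $D\le of$, and we are done.

Let $p=2$. We use an argument of Brauer–Fowler type [BF]. For $y\in G$, the Frobenius–Schur formula shows that $y^2$ has at most
$$\sum_{\chi\in\operatorname{Irr}(G)}|\chi(y^2)|\le\sqrt{k\,|C_G(y^2)|}$$
square roots. Among them are the $|C_G(y^2):C_G(y)|$ conjugates of $y$ under $C_G(y^2)$. Hence
$$k\,|C_G(y^2)|\le(k\,|C_G(y)|)^2.$$
Since $x^o\in s^oA$ centralizes $C_A(s)$, iteration gives $2^D\le(k|C_G(x)|)^o$.

Note that $D\le Kk\le k^2$. So the claim is clear if $|C_G(x)|\ge k^22^f$. Otherwise $D\le o(3L+f)\le o(f+K)$, and the claim follows again. ∎

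**Proposition 7.** *Let $A$ be an abelian normal $p$-subgroup, and suppose that $A$ is elementary or $p=2$. Then $\operatorname{len}(A)\ll k/L$.*

*Proof.* Put $n=\operatorname{len}(A)$. We may assume $n\ge k/L^2$. Fix a $G$-composition series $A=A_0>\dots>A_n=1$, with factors $U_i=A_i/A_{i+1}$. Call $i$ *good* if $\operatorname{cost}_G(U_i)\le K$. By Lemma 3, at least $9n/10$ indices are good.

Let $H$ be the group induced by $G$ on $\bigoplus_iU_i$. It is $K$-linear. The *type* of $x\in G$ is the $H$-class of the image of its $p'$-part. For a type $\theta$ represented by $s$, and an interval $I$ of indices, put
$$d_\theta(i)=\dim C_{U_i}(s),\qquad D_\theta(I)=\sum_{i\in I}d_\theta(i),\qquad D_\theta=D_\theta([0,n)).$$
For $I=[a,b)$ put $W_I=A_a/A_b$. If $x$ has type $\theta$, then
$$|C_{W_I}(x)|\le\min\{p^{D_\theta(I)},\,|C_A(x)|\}. \tag{5}$$
The first bound follows from coprime action. For the second, note that
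$$|C_{W_I}(x)|=|W_I:[W_I,x]|\le|A_a:[A_a,x]|=|C_{A_a}(x)|.$$

*Step 1: vectors whose stabilizers rarely change.* Let $i$ be good and choose $0\ne u_i\in U_i$. Put $\bar X_i=H_{u_i}/O_p(H_{u_i})$. By Lemma 4, $\Phi(\bar X_i)$ is a $p'$-group of small index.

The kernel of $G\to H$ acts on $A$ as a $p$-group. By the Schur–Zassenhaus theorem, $\Phi(\bar X_i)$ lifts to a $p'$-subgroup of $G_{u_i}/C_G(A)$. By coprime action, this subgroup fixes some preimage $v_i\in A_i$ of $u_i$.

For $i<b\le n$, let $X_i(b)$ be the stabilizer in $G$ of $v_iA_b$. Let $\mu_{i,b}(\theta)$ be the proportion of its elements that have type $\theta$.

The type of an element of $G_{u_i}$ depends only on its image in $\bar X_i$. So the distribution $\mu_{i,b}$ depends only on the image of $X_i(b)$ in $\bar X_i$. These images decrease with $b$ and all contain $\Phi(\bar X_i)$. Hence **$\mu_{i,b}$ changes only a tiny number of times as $b$ increases.**

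Let $\mathcal T$ be the set of types occurring in the groups $G_{u_i}$ with $i$ good. These types have small order by Lemma 4. Apply Proposition 5(b) to $H$ and any good $U_i$. It shows that $T=|\mathcal T|$ is small. Each $\mu_{i,b}$ is supported on the types $\theta\in\mathcal T$ with $d_\theta(i)>0$.

*Step 2: windows.* Let $J$ be the set of integers $j$ with $K\le2^j\le\sqrt n$. Then $|J|\ge L/3$.

Let $\theta\in\mathcal T$ and $j\in J$ satisfy $2^j\le D_\theta$. The *$(\theta,j)$-windows* are the nonempty fibres of the map
$$i\mapsto\lfloor D_\theta([0,i))/2^j\rfloor\qquad(0\le i<n).$$
They are intervals, and there are at most $2D_\theta/2^j$ of them. Each window $I$ satisfies $D_\theta(I)\le2^j+K\le2^{j+1}$. If $2^j>D_\theta$, there are no $(\theta,j)$-windows.

We estimate the following sum in two ways:
$$\Sigma=\frac1{|G|}\sum_{\theta\in\mathcal T}\ \sum_{x\text{ of type }\theta}\ \sum_{j\in J}\ \sum_{(\theta,j)\text{-windows }I}|C_{W_I}(x)|.$$

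*Step 3: $\Sigma\le48k$.* Fix $x$ of type $\theta$ and write $|C_A(x)|=p^f$. By (5), the two inner sums total at most
$$4D_\theta\sum_t\frac{p^{\min(f,t)}}t,$$
where $t=2^{j+1}$ runs over powers of 2 exceeding $K$.

The terms with $t\ge f$ form a geometric series with sum at most $4p^f/(f+K)$. Terms with $t<f$ occur only if $f>K$. Since $f/t\le f-t+1$, their sum is at most $4p^f/f\le8p^f/(f+K)$.

By Lemma 6, the total is at most $48|C_G(x)|$. Averaging over $G$ gives $\Sigma\le48k$.

*Step 4: $\Sigma\ge nL/4$.* Let $I=[a,b)$ be a $(\theta,j)$-window. By double counting, $|G|^{-1}\sum_{x\text{ of type }\theta}|C_{W_I}(x)|$ is the sum, over the $G$-orbits on $W_I$, of the proportion of elements of type $\theta$ in a stabilizer. The elements $v_iA_b$, for good $i\in I$, lie in distinct orbits. Therefore
$$\Sigma\ge\sum_{i\text{ good}}\ \sum_{j\in J}\ \sum_{\substack{\theta\in\mathcal T\\ D_\theta\ge2^j}}\mu_{i,b(\theta,j,i)}(\theta), \tag{6}$$
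where $b(\theta,j,i)$ is the right endpoint of the $(\theta,j)$-window containing $i$.

Put $Q=100KT$, a small number. Call $(i,j)$ *regular* if $i$ is good and every $\theta\in\mathcal T$ with $d_\theta(i)>0$ satisfies
$$D_\theta\ge2^j\qquad\text{and}\qquad 2^j/Q\le b(\theta,j,i)-i\le2^jQ.$$
Fix $\theta$ and $j$. We count the indices $i$ with $d_\theta(i)>0$ that violate this condition.

* If $D_\theta<2^j$, there are at most $\sqrt n$ indices with $d_\theta(i)>0$.
* The lower bound on $b-i$ fails for at most $(2D_\theta/2^j)(2^j/Q)\le2Kn/Q$ indices.
* At most $n/(2^jQ)$ windows are longer than $2^jQ$. Each contains at most $2^{j+1}$ indices with $d_\theta(i)>0$. So the upper bound fails for at most $2n/Q$ indices.

Summing over $\theta$ excludes at most $T\sqrt n+4KTn/Q\le n/10$ indices. So for each $j\in J$, at least $4n/5$ pairs $(i,j)$ are regular.

Call a regular pair $(i,j)$ *stable* if $\mu_{i,b}$ is the same for all $b\in(i,n]$ with $2^j/Q\le b-i\le2^jQ$. Each change of $\mu_{i,b}$ affects at most $2\log Q+1$ values of $j$. By Step 1, each $i$ therefore lies in only a tiny number of regular pairs that are not stable. So there are at least $\frac45n|J|-o(nL)\ge nL/4$ stable pairs.

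For a stable pair, the innermost sum in (6) is the total mass of a single probability distribution, so it equals 1. Hence $nL/4\le\Sigma\le48k$. ∎

**Lemma 8.** *Every abelian normal $p$-subgroup $A$ satisfies $\operatorname{len}(A)\ll(k/L)\log L$. If $A$ has exponent at most $p^e$, then also $\operatorname{len}(A)\ll ek/L$.*

*Proof.* Write $A$ additively and put $n_0=\operatorname{len}(\Omega_1(A))$. Proposition 7 gives $n_0\ll k/L$. Multiplication by $p$ lowers the length of a submodule by at most $n_0$. This proves the second claim.

For the first claim put $b=\lceil\log L\rceil$, $B=p^bA$ and $\Omega=\{v\in B:p^bv\ne0\}$. We show that
$$|C_G(x)|\ge p^b\,|\operatorname{Fix}_\Omega(x)|\qquad\text{for all }x\in G. \tag{7}$$
Let $o$ be the order of $xA$, so that $|C_G(x)|\ge o|C_A(x)|$. We may assume that $o<p^b$ and that $x$ fixes a point of $\Omega$.

Choose $v\in C_B(x)$ of maximal order $m$. Then $m>p^b$. Write $v=p^bw$ and put $w'=\sum_{i=0}^{o-1}w^{x^i}\in C_A(x)$. Since $p^bw'=ov\ne0$, the order of $w'$ is at least $p^bm/o$. As $C_B(x)$ has exponent $m$, we get $|C_A(x):C_B(x)|\ge p^b/o$. This proves (7).

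The set $\Omega$ maps equivariantly onto $p^{2b}A\setminus\{0\}$, so it has at least $\operatorname{len}(p^{2b}A)$ orbits. Averaging (7) gives
$$k\ge p^b\operatorname{len}(p^{2b}A)\ge L\,(\operatorname{len}(A)-2bn_0).$$
The first claim follows. ∎

## 5. Proofs of Theorems A and B

Let $N$ be a nilpotent normal subgroup of $G$, of class $c$. Let $n$ be the largest value of $\operatorname{len}(A)$ over the abelian subgroups $A\le N$ of prime power order that are normal in $G$. We claim that
$$\log|N|\ll k+nL. \tag{8}$$

Applying (4) to the lower central factors of $N$ gives
$$\log|N|\le c\log(k|G:F(G)|).$$
If $c<k/K$, then (8) follows from (3).

Suppose $c\ge k/K$. Choose a Sylow subgroup $P$ of $N$ of class $c$. A $G$-composition series of $P$ has at least $c$ factors. By Lemma 3, one of them has cost at most $K$. Proposition 5(a) now gives $|G:F(G)|\le k^{O(1)}$, and so $\log|N|\ll cL$.

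The subgroup $\gamma_{\lfloor c/2\rfloor+1}(P)$ is abelian and normal in $G$, and its length is at least $c/2$. Hence $c\le2n$, which proves (8).

Now take $N=F(G)$. By (3), $\log|G:F(G)|\ll k$. Under the hypothesis of Theorem B, Proposition 7 (for $p=2$) and Lemma 8 (for odd $p$) give $nL\ll ek$. This proves Theorem B.

For arbitrary $G$, Lemma 8 gives
$$\log|G|\ll k\log\log k.$$
If $k\ge\log|G|$, Theorem A is trivial. Otherwise $\log\log k\le\log\log\log|G|$, and Theorem A follows. ∎

Taking $N=O_2(G)$ in (8), and using (3) and Proposition 7, gives
$$\log|G|_2\ll k(G)\qquad\text{for every finite group }G, \tag{9}$$
where $|G|_2$ is the 2-part of $|G|$.

## 6. Proof of Theorem C

Now let $p=2$, $k=k(B_0)$ and $L=\log k$. We may assume $P\neq1$, so that $k\ge2$. As in [RSV], we use three facts, where $N\trianglelefteq G$.

* By (2), $G$ has at most $k$ classes of 2-elements.
* We have $k(B_0(G/N))\le k$.
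* $G$ has at most $k$ orbits on $\operatorname{Irr}(B_0(N))$ [N, Theorem 9.4].

We may assume $O_{2'}(G)=1$. Let $R$ be the solvable radical. We bound $|R|_2$ and $|G/R|_2$ separately.

**The radical.** Put $Q=O_2(G)$, $Z=Z(Q)$ and $C=C_G(Q)$. By [N, 9.21], $B_0$ is the only block covering $B_0(C)$. Hence $k(G/C)\le k$. Since $R\cap C=Z$, inequality (9) gives $\log|R/Z|_2\ll k$.

Put $H=G/C_G(Z)$. Then $k(H)\le k$, and $H$ has at most $k$ orbits on $Z$. So $|Z|\le k|H|$. By (3), $\log|H:F(H)|\ll L^4$, and by (9), $\log|O_2(H)|\ll k$. It remains to bound the odd part $O$ of $F(H)$.

By Thompson's $A\times B$ lemma and coprime action, $O$ acts faithfully on $V=\Omega_1(C_Z(O_2(H)))$. Put $k'=k|H:F(H)|$. Then $k(O)\le k'$, and $O$ has at most $k'$ orbits on $V$.

Decompose $V$ into $t$ summands permuted by $O$, with each stabilizer acting primitively on its summand. By (E3), $t\ll\log k'\ll L^4$. A primitive nilpotent linear group of odd order is cyclic. So the kernel of the permutation action is abelian of index at most $t!$, and its order is at most $t!\,k'$. Hence $\log|O|\ll L^5\ll k$.

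It follows that $\log|Z|\ll k$, and so $\log|R|_2\ll k$.

**The quotient.** Write $\operatorname{Soc}(G/R)=S_1\times\dots\times S_t$. Then
$$\log|G/R|_2\le t+\sum_i\log|\operatorname{Aut}S_i|_2.$$
For a nonabelian simple group $S$, let $a(S)\ge1$ be the number of $\operatorname{Aut}(S)$-orbits on nontrivial 2-elements. Let $b(S)$ be the number of orbits on nontrivial characters in $B_0(S)$.

There are at least $1+u(m-1)$ multisets of size $u$ on $m$ symbols. Apply this to each isomorphism type of factor. The three facts above then give $\sum_ia(S_i)\le k$ and $\sum_ib(S_i)\le k$. So it suffices to prove
$$\log|\operatorname{Aut}S|_2\ll a(S)+b(S). \tag{10}$$
We may ignore finitely many groups. We may also ignore the groups ${}^2G_2(q^2)$, for which $|\operatorname{Aut}S|_2=8$.

If $S=A_n$, the involutions give $a(S)\ge\lfloor n/4\rfloor$, which suffices.

If $S$ is of Lie type in characteristic 2, then $B_0(S)$ contains every irreducible character except the Steinberg character [Hu]. By (E4),
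$$b(S)\ge k(S)/|\operatorname{Out}S|-2\gg\rho^2\log q,$$
which suffices.

Let $S$ be of Lie type in odd characteristic, and put $2^h=(q^2-1)_2$. The order formulas give $\log|\operatorname{Aut}S|_2\ll\rho h$. The group $S$ has a section $\mathrm{PSL}_2(q)$, which has an element of order $2^{h-2}$. So $a(S)\ge h-2\gg h$, and (10) follows if $\rho<100$.

If $\rho\ge100$, then $S$ contains a natural $\mathrm{SL}_{2j}(q)$ with $j=\lfloor\rho/20\rfloor$. For $1\le i\le j$ and $1\le u<h$, take a block diagonal element with $i$ equal blocks of order $2^u$ in $\mathrm{SL}_2(q)$ and the identity elsewhere. Its order determines $u$. The codimension of its largest eigenspace on the natural module determines $i$. Both quantities are preserved by $\operatorname{Aut}S$, so $a(S)\ge j(h-1)\gg\rho h$.

This proves (10) and Theorem C. ∎
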